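\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\den}{den}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{The Erd\H{o}s discrepancy problem for prime power differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

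\begin{document}
\maketitle

\begin{abstract}
We prove that for every $f\colon\N\to\{-1,+1\}$ the sums
$$ f(d)+f(2d)+\dots+f(nd) $$
are unbounded even if $d$ is required to be a prime or a power of two. This settles the prime power variant of the Erd\H{o}s discrepancy problem. More generally, a set of differences containing the primes forces unbounded discrepancy exactly when its elements are divisible by arbitrarily large powers of two. The corresponding statement for unit vectors is false.

The proof has three steps. We replace $f$ by a stationary random sequence. The entropy decrement argument then shows that bounded discrepancy along primes confines the spectrum of this sequence to the rationals, with a strong bound on the mass at large denominators. Finally, an inequality for cyclotomic integers shows that an integer-valued sequence with such a spectrum is periodic.
\end{abstract}

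\section{Introduction}

Let $D$ be a set of natural numbers. The \emph{$D$-discrepancy} of a sequence $f\colon\N\to\C$ is
$$ \sup_{d\in D,\ n\in\N}\left|\sum_{j=1}^n f(jd)\right|. $$
Tao \cite{tao}, answering a question of Erd\H{o}s \cite{erdos}, proved that every sequence of signs has infinite $\N$-discrepancy. We ask which differences $d$ are needed for this conclusion. Call a set $P$ of primes \emph{full} if
$$ \limsup_{x\to\infty}\frac{\sum_{p\le x,\ p\in P}1/p}{\sum_{p\le x}1/p}=1. $$
For instance, $P$ may consist of all sufficiently large primes. Our main result is the following criterion.

\begin{theorem}[Restricted differences]\label{main}
Let $D\subset\N$ contain a full set of primes. The following are equivalent.
\begin{itemize}
\item[(i)] Every $f\colon\N\to\{-1,+1\}$ has infinite $D$-discrepancy.
\item[(ii)] For every $k$, some element of $D$ is divisible by $2^k$.
\end{itemize}
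\end{theorem}

In particular we obtain

\begin{corollary}[Prime power differences]\label{pp}
For every $f\colon\N\to\{-1,+1\}$ and every $C$, there are $n\in\N$ and a number $d$, either a prime or a power of two, such that $|\sum_{j=1}^n f(jd)|>C$.
\end{corollary}

The case of prime power differences was among the variants discussed around the {\tt Polymath5} project \cite{polymath,kalai}; see \cite{gowers} for an account of that project. We know of no earlier solution. The proof in \cite{tao} begins by averaging over differences with arbitrarily many prime factors, which replaces $f$ by a random completely multiplicative function. The quantitative version of McNamara \cite{mcnamara} and the weighted versions of Frantzikinakis \cite{frantz} use the same reduction. Other later work classifies multiplicative functions with bounded partial sums \cite{klurman,km,kmpt}, or strengthens the underlying correlation estimates for multiplicative functions \cite{openai}. When only prime powers are allowed as differences, there is no such reduction to multiplicative functions.

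The following examples show what a proof of Corollary \ref{pp} has to take into account.

\begin{example}[Powers of two alone]
Let $f(n)=(-1)^{s(n)}$, where $s(n)$ is the sum of the binary digits of $n$. Then $f(2n)=f(n)$ and $f(2n+1)=-f(2n)$, so every sum $\sum_{j=1}^n f(2^kj)$ has absolute value at most $2$.
\end{example}

\begin{example}[Primes alone]\label{periodic}
Let $f(n)=(-1)^{\lfloor n/2^k\rfloor}$, and suppose that $2^{k+1}\nmid d$. There is $j_0\le 2^k$ such that $j_0d$ is an odd multiple of $2^k$, and then $f((j+j_0)d)=-f(jd)$ for all $j$. Hence the sums along $d$ are bounded by $2^k$. This proves that (i) implies (ii) in Theorem \ref{main}. The case $k=1$ gives a sequence with bounded discrepancy along all primes.
\end{example}

\begin{example}[Sixth roots of unity]\label{sixth}
Let $f(n)=e^{2\pi in/6}$. No prime power $d$ is divisible by $6$, so $|\sum_{j=1}^n f(jd)|\le 2$ for all such $d$. Thus Corollary \ref{pp} fails for unit complex numbers. In particular, it cannot be proved by an argument that applies to all unit vectors in a Hilbert space, as the argument of \cite{tao} does.
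\end{example}

\begin{example}[Doubly logarithmic growth]\label{slow}
Put $\rho_0=1/66$. For $i\ge1$, let $q_i$ be the least odd multiple of $3^{i+1}$ exceeding $1/\rho_{i-1}$, and put $\rho_i=\rho_{i-1}-1/q_i$. Then $0<\rho_i\le 2\cdot3^{i+1}\rho_{i-1}^2$, and induction gives
$$ 54\cdot 3^i\rho_i\le (9/11)^{2^i}. $$
So the $q_i$ grow doubly exponentially, $\sum_i1/q_i=1/66$, and $\rho_i\le\rho_{i-1}/3$. Let $A$ be the union of $16$ residue classes modulo $33$ that contain no multiple of $3$, and of the classes $-3^i \pmod{q_i}$ for $i\ge1$. These classes are disjoint, as one sees from the power of $3$ dividing their elements. Their moduli are odd, and their densities add up to $1/2$. Define
$$ f(n):=(-1)^n\,(2\cdot 1_A(n)-1). $$
Let $N$ be large, and let $I\ll\log\log N$ be the last index with $q_I\le 2N$. The classes with $i>I$ do not meet $[1,N]$, and their total density is $\rho_I\le 3/(2q_{I+1})\le1/N$.

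Suppose that $nd\le N$. If $d$ is odd, each of the other $16+I$ classes contributes an alternating sum to $\sum_{j\le n}f(jd)$. If $d\ge2$ is a power of two, each of them, of modulus $q$ say, contains $n/q+O(1)$ of the numbers $d,2d,\dots,nd$. In both cases
$$ \sum_{j=1}^n f(jd)\ll\log\log N. $$
The divergence in Corollary \ref{pp} can therefore be much slower than the logarithmic divergence of the Borwein--Choi--Coons examples \cite{bcc} in the unrestricted problem.
\end{example}

The sequence in Example \ref{periodic} is periodic, and the one in Example \ref{slow} is a limit of periodic sequences. We deduce Theorem \ref{main} from an inverse theorem, which says that periodicity is the only mechanism that keeps the sums along primes bounded.

\begin{theorem}[Inverse theorem]\label{inverse}
Let $f\colon\N\to\Z$ be bounded, let $\alpha\in\R$, and suppose that $f-\alpha$ has finite $P$-discrepancy for some full set $P$ of primes. Then there is a periodic sequence $g\colon\Z\to\Z$ that agrees with $f$ on arbitrarily long intervals.
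\end{theorem}

Following \cite{tao}, we prove this by passing to a random object, for which discrepancy becomes a second moment. A \emph{stationary pair} $(\bF,\bY)$ consists of a random sequence $\bF=(\bF(n))_{n\in\Z}$, with values in a finite set $\mathcal A\subset\Z$, and random residues $\bY_p\in\Z/p\Z$, one for each prime $p$, such that:
\begin{itemize}
\item the $\bY_p$ are uniformly distributed and independent of one another;
\item the pair $\big((\bF(n+1))_n,(\bY_p+1)_p\big)$ has the same law as $(\bF,\bY)$.
\end{itemize}
Nothing is assumed about the dependence between $\bF$ and $\bY$.

\begin{theorem}[Stochastic form of the inverse theorem]\label{stoch}
Let $(\bF,\bY)$ be a stationary pair, let $\alpha,B\in\R$, and let $P$ be a full set of primes. Suppose that
\begin{equation}\label{hyp}
\E\Bigg(\bigg|\sum_{j=1}^K(\bF(jp)-\alpha)\bigg|^2\ \Bigg|\ \bY_p=0\Bigg)\le B
\end{equation}
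for all $K\in\N$ and $p\in P$. Then $\bF$ is almost surely periodic.
\end{theorem}

The reduction to this statement is given in Section \ref{reduction}. To prove it we use the spectral measure. By Herglotz's theorem, a bounded real stationary sequence $\bG$ has a finite positive measure $\sigma_\bG$ on $\R/\Z$ such that
\begin{equation}\label{herglotz}
\E\Big|\sum_i c_i\bG(n_i)\Big|^2=\int\Big|\sum_i c_ie(n_i\theta)\Big|^2\,d\sigma_\bG(\theta)
\end{equation}
for any finitely many $c_i\in\C$ and $n_i\in\Z$. Let $\den\theta$ be the denominator of $\theta$, that is, its order in $\R/\Z$; it is infinite for irrational $\theta$. Put
$$ w(q):=\frac{q^2}{\phi(q)},\qquad w(\infty):=\infty, $$
and define the \emph{energy} of $\bG$ by
$$ \En(\bG):=\int w(\den\theta)\,d\sigma_\bG(\theta). $$
In particular, finite energy forces $\sigma_\bG$ to be carried by the rationals. Theorem \ref{stoch} follows from two estimates for this quantity.

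\begin{proposition}[Upper bound for the energy]\label{upper}
Under the hypotheses of Theorem \ref{stoch}, we have $\En(\bF-\alpha)\le2\pi^2B$.
\end{proposition}

\begin{proposition}[Lower bound for the energy]\label{lower}
If $\bG$ is a bounded stationary sequence of integers, then
$$ \P\big(\bG(n)\ne0\text{ for some }n\in\Z\big)\le\En(\bG). $$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{stoch} from the two propositions]
Write $\sigma=\sigma_{\bF-\alpha}$. For $t\in\N$, the sequence $\bG_t(n):=\bF(n+t)-\bF(n)$ is stationary and integer-valued, and its spectral measure is $|e(t\theta)-1|^2\,d\sigma(\theta)$. By Proposition \ref{lower},
$$ \P(\bF\text{ does not have period }t)\le 4\int_{\den\theta\nmid t}w(\den\theta)\,d\sigma(\theta). $$
By Proposition \ref{upper} and dominated convergence, the right-hand side tends to zero along $t=m!$.
\end{proof}

These propositions correspond to the two main steps of \cite{tao}. There, bounded partial sums first force large two-point correlations, and hence a resemblance to a Dirichlet character. The discrepancy of the resulting structured sequence is then split into orthogonal pieces with different moduli, each of which contributes a constant.

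Proposition \ref{upper}, proved in Section \ref{entropy}, is our version of the first step. In place of the Elliott-type theorem of \cite{tao-elliott} it uses only the entropy decrement argument from that paper, in a conditional form taken from Tao and Ter\"av\"ainen \cite{tt}. That this argument applies to arbitrary bounded sequences was already exploited by Frantzikinakis and Host \cite{fh}. Bounding discrepancy from below by averaging a spectral identity over the difference goes back to Roth \cite{roth}.

Proposition \ref{lower}, proved in Section \ref{integrality}, is our version of the second step, and is the main new ingredient. The constant contribution now comes from the norm of a cyclotomic integer, with no multiplicativity needed. Klurman \cite{klurman} deduced periodicity from a sum over denominators in the case of multiplicative functions. For other spectral conditions that force a finitely valued stationary sequence to be periodic, see \cite{bsw}.

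In Section \ref{densities} we extend Theorem \ref{main} from balanced two-colourings to sets of any prescribed density.

\begin{remark}
The only facts about primes that we use are the equidistribution theorems of Dirichlet and Vinogradov. In particular, we obtain a proof of Erd\H{o}s's original conjecture that avoids the Matom\"aki--Radziwi{\l}{\l} theorem \cite{mr}. We do not recover the vector-valued theorem of \cite{tao}, and we give no explicit rate of divergence. We do not know whether Example \ref{slow} is optimal, or whether a full set of primes can be replaced by an arbitrary set of primes of positive relative density.
\end{remark}

\subsection{Notation}

We write $\N=\{1,2,\dots\}$ and $e(\theta)=e^{2\pi i\theta}$. Both $X\ll Y$ and $X=O(Y)$ mean that $|X|$ is at most a constant times $Y$. The letter $p$ is reserved for primes, $v_p(n)$ is the exponent of $p$ in $n$, and $\phi$ is Euler's function. Since $w(q)=q\prod_{p\mid q}\frac p{p-1}$, we have
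\begin{equation}\label{mono}
w(q)\le w(q')\qquad\text{whenever }q\mid q'.
\end{equation}
Random objects are set in boldface. Shannon entropy and mutual information, with natural logarithms, are denoted by $H$ and $I$; the properties we need can be found in \cite{ct}.

\section{Reduction to a stationary sequence}\label{reduction}

We first deduce Theorem \ref{inverse} from Theorem \ref{stoch}. Let $\mathcal A$ be the range of $f$, and let $C$ be the $P$-discrepancy of $f-\alpha$. Extend $f$ to $\Z$ by setting $f(n):=f(1)$ for $n\le0$. Let $\mathbf n$ be uniform on $\{1,\dots,N\}$, and consider the random point
$$ \big((f(\mathbf n+h))_{h\in\Z},\ (\mathbf n\bmod p)_p\big)\in\mathcal A^\Z\times\prod_p\Z/p\Z. $$
This space is compact and metrisable, so the laws of these points converge weakly along some sequence $N\to\infty$. Let $(\bF,\bY)$ have the limiting law. The $\bY_p$ are uniform and independent by the Chinese remainder theorem. The law of $\mathbf n+1$ differs from that of $\mathbf n$ by $O(1/N)$ in total variation. Hence $(\bF,\bY)$ is a stationary pair.

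Suppose that $p\in P$ divides $n\in\N$. Then $\sum_{j=1}^K(f(n+jp)-\alpha)$ is the difference of two initial sums along the multiples of $p$, so its absolute value is at most $2C$. Events that involve finitely many coordinates are open and closed, so this bound passes to the limit. Thus \eqref{hyp} holds with $B=4C^2$.

By Theorem \ref{stoch}, $\bF$ is almost surely periodic. There are only countably many periodic sequences in $\mathcal A^\Z$, so one of them, say $u$ with period $t$, satisfies $\P(\bF=u)>0$. Consequently, for every $L$ there is $n_L\in\N$ such that $f(n_L+h)=u(h)$ for $1\le h\le L$. Infinitely many of the $n_L$ lie in a single residue class $c$ modulo $t$, and $g(n):=u(n-c)$ agrees with $f$ on the corresponding intervals $(n_L,n_L+L]$. This proves Theorem \ref{inverse}.

Next we deduce Theorem \ref{main}. By Example \ref{periodic}, it remains to show that (ii) implies (i). Suppose that $f\colon\N\to\{-1,+1\}$ has finite $D$-discrepancy. Apply Theorem \ref{inverse} with $\alpha=0$, and let $t$ be a period of $g$. Since $g$ agrees with $f$ on a full period, it takes values in $\{-1,+1\}$.

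Choose $d\in D$ with $v_2(d)\ge v_2(t)$. The sequence $j\mapsto g(jd)$ has the odd period $s=t/\gcd(d,t)$. Its sum over any $s$ consecutive values of $j$ is therefore one and the same odd integer, and in particular is not zero. On the long intervals where $f=g$, the sums of $f$ over consecutive multiples of $d$ thus become arbitrarily large. Each such sum is a difference of two initial sums along $d$, which is a contradiction.

\begin{remark}
Uniformity in $d$ was used only for primes. So if a sequence of signs has finite discrepancy along the primes, then there is $k$ such that the sums $\sum_{j\le n}f(jd)$ are unbounded in $n$ for \emph{each} multiple $d$ of $2^k$.
\end{remark}

\section{Applying the entropy decrement argument}\label{entropy}

This section is devoted to Proposition \ref{upper}. We begin by showing that the conditioning in \eqref{hyp} has little effect for most primes.

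\begin{lemma}\label{decrement}
Let $(\bF,\bY)$ be a stationary pair, let $K\in\N$, and let $\Psi\colon\mathcal A^K\to\R$. Put
$$ \Psi_p:=\Psi(\bF(p),\bF(2p),\dots,\bF(Kp)),\qquad \Delta_p:=\E(\Psi_p\mid\bY_p=0)-\E\Psi_p. $$
Then $\sum_p\Delta_p^2/p<\infty$.
\end{lemma}

\begin{proof}
For $m\ge0$ define
$$ N_m:=(K+1)2^{m+1},\qquad \bX_m:=(\bF(1),\dots,\bF(N_m)),\qquad \bZ_m:=(\bY_p)_{p\le2^m}. $$
The numbers $a_m:=H(\bX_m\mid\bZ_m)/N_m$ lie in $[0,\log|\mathcal A|]$.

The block $\bX_{m+1}$ consists of $\bX_m$ followed by its shift by $N_m$. This shift changes $\bZ_{m+1}$ by a bijection. By stationarity, the two halves therefore have the same entropy conditionally on $\bZ_{m+1}$, and subadditivity gives
$$ a_{m+1}\le H(\bX_m\mid\bZ_{m+1})/N_m. $$
By the chain rule,
\begin{align*}
H(\bX_m\mid\bZ_m)-H(\bX_m\mid\bZ_{m+1})&=\sum_{2^m<p\le2^{m+1}}I\big(\bX_m;\bY_p\mid(\bY_{p'})_{p'<p}\big)\\
&\ge\sum_{2^m<p\le2^{m+1}}I(\bX_m;\bY_p),
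\end{align*}
where the inequality holds because $\bY_p$ is independent of $(\bY_{p'})_{p'<p}$. The last sum is thus at most $N_m(a_m-a_{m+1})$. We have $N_m<2(K+1)p$ for every prime $p$ in it, so summing over $m$ gives
\begin{equation}\label{info}
\sum_{m\ge0}\ \sum_{2^m<p\le2^{m+1}}\frac{I(\bX_m;\bY_p)}p\le2(K+1)\log|\mathcal A|.
\end{equation}

Now fix a prime $p\in(2^m,2^{m+1}]$. For $y\in\Z/p\Z$, let $s\in\{0,\dots,p-1\}$ satisfy $y+s=0$, and set
$$ \Theta(\bX_m,y):=\Psi(\bF(s+p),\dots,\bF(s+Kp)). $$
All the indices here lie in $[1,N_m]$. By stationarity, each of the $p$ values of $s$ contributes $\E(\Psi_p1_{\bY_p=0})$ to $\E\,\Theta(\bX_m,\bY_p)$. Hence
$$ \E\,\Theta(\bX_m,\bY_p)=\E(\Psi_p\mid\bY_p=0). $$
If instead $\bY'$ is uniform on $\Z/p\Z$ and independent of $\bF$, then stationarity gives $\E\,\Theta(\bX_m,\bY')=\E\Psi_p$. By Pinsker's inequality, the laws of $(\bX_m,\bY_p)$ and $(\bX_m,\bY')$ are at $\ell^1$ distance at most $(2I(\bX_m;\bY_p))^{1/2}$. Therefore
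$$ \Delta_p^2\le2\|\Psi\|_\infty^2\,I(\bX_m;\bY_p), $$
and the lemma follows from \eqref{info}.
\end{proof}

We now prove Proposition \ref{upper}. Write $\sigma=\sigma_{\bF-\alpha}$, and let $\sigma_q$ be the mass that $\sigma$ gives to the points of denominator $q$, for $q\in\N\cup\{\infty\}$. Fix $K$, and put
$$ T_K(\theta):=\Big|\sum_{j=1}^Ke(j\theta)\Big|^2,\qquad \Psi(x_1,\dots,x_K):=\Big|\sum_{j=1}^K(x_j-\alpha)\Big|^2. $$
By \eqref{herglotz} and \eqref{hyp},
$$ \int T_K(p\theta)\,d\sigma(\theta)=\E\Psi_p\le B+|\Delta_p|+\|\Psi\|_\infty1_{p\notin P} $$
for every prime $p$.

Average this over $p\le x$ with weights proportional to $1/p$, and let $x\to\infty$ along a sequence on which the proportion of the weight carried by $P$ tends to $1$. By Lemma \ref{decrement} and the Cauchy--Schwarz inequality, the average of $|\Delta_p|$ tends to zero. So the average of the right-hand side tends to $B$.

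For the left-hand side we use two classical theorems; see \cite{ik}. If $\theta$ is irrational, then $p\theta$ is equidistributed modulo one by Vinogradov's theorem. By partial summation this remains true with the weights $1/p$, so the average of $T_K(p\theta)$ tends to $\int_0^1T_K=K$. If $\theta$ has denominator $q$, then by Dirichlet's theorem $p\theta$ is equidistributed, with these weights, among the $\phi(q)$ points of denominator $q$. Since $0\le T_K\le K^2$, dominated convergence yields
\begin{equation}\label{spectral}
K\sigma_\infty+\sum_{q\ge1}\frac{\sigma_q}{\phi(q)}\sum_{\den\xi=q}T_K(\xi)\le B.
\end{equation}

This holds for every $K$. As $T_K(0)=K^2$, it follows that $\sigma_\infty=\sigma_1=0$. For $q\ge2$ we keep only the term $\xi=1/q$, for which
$$ \lim_{R\to\infty}\frac1R\sum_{K=1}^RT_K(1/q)=\lim_{R\to\infty}\frac1R\sum_{K=1}^R\frac{\sin^2(\pi K/q)}{\sin^2(\pi/q)}=\frac1{2\sin^2(\pi/q)}\ge\frac{q^2}{2\pi^2}. $$
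Averaging \eqref{spectral} over $K\le R$ and applying Fatou's lemma, we find that $\sum_qw(q)\sigma_q\le2\pi^2B$. This is Proposition \ref{upper}.

\section{The energy of an integer-valued sequence}\label{integrality}

In this section we prove Proposition \ref{lower}. The idea is to extract from $\bG$ an integer-valued function on a finite cyclic group without increasing the energy. Averaging over residue classes would destroy integrality, so we sample at a suitable set of representatives instead.

\begin{lemma}[Choice of representatives]\label{lift}
Let $q\mid M$. There is a map $\iota\colon\Z/q\Z\to\Z$ with the following properties.
\begin{itemize}
\item[(a)] $\iota(r)\equiv r\pmod q$ for all $r$.
\item[(b)] If $\den\theta$ divides $M$, then the function $r\mapsto e(\theta\iota(r))$ on $\Z/q\Z$ has period $\gcd(q,\den\theta)$.
\end{itemize}
\end{lemma}

\begin{proof}
For each $p\mid M$, let $r_p$ be the least non-negative residue of $r$ modulo $p^{v_p(q)}$; thus $r_p=0$ if $p\nmid q$. Use the Chinese remainder theorem to choose $\iota(r)$ with
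$$ \iota(r)\equiv r_p\pmod{p^{v_p(M)}}\qquad\text{for all }p\mid M. $$
Then (a) is clear. If $a\le v_p(M)$, the residue of $\iota(r)$ modulo $p^a$ is that of $r_p$, so it is determined by $r$ modulo $p^{\min(a,v_p(q))}$. Hence for $m\mid M$, the residue of $\iota(r)$ modulo $m$ is determined by $r$ modulo $\gcd(q,m)$. Taking $m=\den\theta$ gives (b).
\end{proof}

For a function $g\colon\Z/W\Z\to\C$ and a frequency $\xi\in\R/\Z$ with $\den\xi\mid W$, write
$$ \hat g(\xi):=\frac1W\sum_{r\in\Z/W\Z}g(r)e(-r\xi),\qquad \En_W(g):=\sum_{\den\xi\mid W}w(\den\xi)\,|\hat g(\xi)|^2. $$
If $g$ has period $m\mid W$, then $\hat g$ vanishes at all frequencies whose denominator does not divide $m$. So, by Parseval's identity and \eqref{mono},
\begin{equation}\label{unimod}
\En_W(g)\le w(m)\qquad\text{if $g$ has period $m\mid W$ and $|g|=1$.}
\end{equation}

\begin{lemma}[Integrality]\label{gap}
If $g\colon\Z/W\Z\to\Z$ is not identically zero, then $\En_W(g)\ge1$.
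\end{lemma}

\begin{proof}
Let $q$ be the largest denominator of a frequency at which $\hat g$ is non-zero. Take $\iota\colon\Z/q\Z\to\Z$ from Lemma \ref{lift} with $M=W$, and consider the integer-valued function on $\Z/q\Z$ given by
$$ h(r):=g(\iota(r))=\sum_{\den\xi\mid W}\hat g(\xi)\,e(\xi\iota(r)). $$
A term with $\den\xi>q$ vanishes. A term with $\den\xi<q$ has as a period a proper divisor of $q$, by property (b), so it does not contribute to the Fourier coefficients of $h$ at frequencies of denominator $q$. A term with $\den\xi=q$ equals $\hat g(\xi)e(\xi r)$, by property (a). Therefore, for every $a$ coprime to $q$,
$$ q\,\hat g(a/q)=q\,\hat h(a/q)=\sum_{r\in\Z/q\Z}h(r)e(-ar/q). $$

These $\phi(q)$ numbers are the images of a single element of $\Z[e(1/q)]$ under the $\phi(q)$ embeddings of the $q$-th cyclotomic field. By the choice of $q$, this element is not zero. The product of the numbers is its norm, which is a non-zero integer. The inequality of arithmetic and geometric means now gives
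$$ \sum_{\den\xi=q}|q\,\hat g(\xi)|^2\ge\phi(q). $$
Hence $\En_W(g)\ge w(q)\phi(q)/q^2=1$.
\end{proof}

We can now prove Proposition \ref{lower}. We may assume that $\En(\bG)$ is finite, so that $\sigma_\bG$ is carried by the rationals. For $m\in\N$ put
$$ \tau(m):=\sigma_\bG(\{\theta:\den\theta\nmid m\}). $$
Then $\tau(m!)\to0$ as $m\to\infty$.

Let $L,W,M\in\N$ with $W\mid M$. Take $\iota\colon\Z/W\Z\to\Z$ from Lemma \ref{lift}, and define a random integer-valued function on $\Z/W\Z$ by
$$ \mathbf g(r):=\bG(\iota(r)). $$
Each Fourier coefficient of $\mathbf g$ is a fixed linear combination of values of $\bG$. Applying \eqref{herglotz} to each coefficient, we obtain
$$ \E\,\En_W(\mathbf g)=\int\En_W\big(r\mapsto e(\theta\iota(r))\big)\,d\sigma_\bG(\theta). $$
If $\den\theta\mid M$, then the integrand is at most $w(\gcd(W,\den\theta))\le w(\den\theta)$, by Lemma \ref{lift}(b), \eqref{unimod} and \eqref{mono}. For all other $\theta$ it is at most $w(W)$, by \eqref{unimod}. Together with Lemma \ref{gap}, this gives
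\begin{equation}\label{sample}
\P(\mathbf g\text{ is not identically zero})\le\E\,\En_W(\mathbf g)\le\En(\bG)+w(W)\tau(M).
\end{equation}

It remains to compare $\mathbf g$ with $\bG$. Given $n\in\Z$, put $n':=\iota(n\bmod W)$, so that $n'\equiv n\pmod W$. Since $\bG$ is integer-valued,
$$ \P\big(\bG(n)\ne\mathbf g(n\bmod W)\big)\le\E|\bG(n)-\bG(n')|^2=\int|e(n\theta)-e(n'\theta)|^2\,d\sigma_\bG(\theta)\le4\tau(W). $$
Combining this with \eqref{sample} and the union bound, we conclude that
$$ \P\big(\bG(n)\ne0\text{ for some }|n|\le L\big)\le\En(\bG)+w(W)\tau(M)+4(2L+1)\tau(W). $$
Let first $M$, and then $W$, tend to infinity through factorials, and finally let $L\to\infty$. This proves Proposition \ref{lower}, and with it Theorems \ref{stoch}, \ref{inverse} and \ref{main}.

\section{Sets of other densities}\label{densities}

A sequence of signs has finite $D$-discrepancy when the set on which it equals $+1$ occupies half of every progression $\{d,2d,\dots,nd\}$ with $d\in D$, up to a bounded error. The inverse theorem also decides the corresponding question for every other proportion.

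\begin{theorem}\label{alpha}
Let $D\subset\N$ contain a full set of primes, and let $0<\alpha<1$. There is a set $A\subset\N$ with
\begin{equation}\label{balanced}
\sup_{d\in D,\ n\in\N}\big|\,|A\cap\{d,2d,\dots,nd\}|-\alpha n\,\big|<\infty
\end{equation}
if and only if $\alpha$ is rational and, for every prime $p$ dividing its denominator, $v_p$ is bounded on $D$.
\end{theorem}

\begin{proof}
Suppose that \eqref{balanced} holds. By Theorem \ref{inverse}, there is a sequence $g\colon\Z\to\{0,1\}$, of period $t$ say, that agrees with $1_A$ on arbitrarily long intervals. Let $d\in D$. The sequence $j\mapsto g(jd)$ has period $s=t/\gcd(d,t)$, and \eqref{balanced} forces its mean to be $\alpha$. Hence $\alpha s$ is an integer. So $\alpha$ is rational, and each prime $p$ dividing its denominator also divides $s$. This means that $v_p(d)<v_p(t)$, a bound that does not depend on $d$.

Conversely, let $\alpha=a/b$ in lowest terms, and suppose that $v_p(d)\le k_p$ for all $p\mid b$ and $d\in D$. Put $m:=\prod_{p\mid b}p^{k_p}$, and let $A$ be the set of $n$ such that $\lfloor n/m\rfloor$ is congruent to one of $0,1,\dots,a-1$ modulo $b$. This set has period $bm$. For $d\in D$, the number $d':=\gcd(d,bm)$ divides $m$. Modulo $bm$, the multiples of $d$ cycle through the multiples of $d'$, and each of the $b$ blocks $[im,(i+1)m)$ contains exactly $m/d'$ of these. Thus a proportion exactly $\alpha$ of each cycle lies in $A$, and the supremum in \eqref{balanced} is at most $bm$.
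\end{proof}

For example, the densities $\alpha\in(0,1)$ that can be attained with bounded error along all prime differences are precisely the rational ones, and none can be attained along all prime power differences.

\end{document}
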